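\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{assumption}{Assumption}
\newtheorem{Remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\En}{\mathcal E}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}

\title{Power-law and exponential ergoregion instability in Einstein-Maxwell-Scalar field models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a probe scalar field, non-minimally coupled to an electromagnetic background, is unstable on horizonless stationary asymptotically flat spacetimes with an ergoregion, and we obtain growth rates. Without any symmetry beyond stationarity, the energy $\En$ of generic smooth compactly supported data satisfies $\limsup_{t\to\infty}t^{-\alpha}\En(t)=\infty$ for every $\alpha<1/2$. The usual unique continuation hypothesis is not needed if the outer ergosurface has one regular timelike point. In axisymmetry, each large azimuthal number $m$ carries of order $m^2$ exponentially growing modes, and the radiated energy diverges exponentially. The results apply in particular to $\Box_g\phi=0$, where they strengthen the unboundedness theorem of Moschidis.
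\end{abstract}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

A wave inside an ergoregion can have negative energy. If no horizon absorbs it, radiation to infinity makes that energy more negative still. This mechanism, found by Friedman \cite{Friedman}, restricts which rapidly rotating objects can mimic black holes. The associated growing modes have been computed for particular stars by WKB and numerical methods \cite{Comins,Yoshida,Cardoso,Siemonsen}.

The closest rigorous result is due to Moschidis \cite{Moschidis}. Assuming unique continuation across part of the ergosurface, he proved that $\Box_g\phi=0$ has solutions with smooth compactly supported data and unbounded energy. His proof builds on methods for logarithmic decay. It also covers other dimensions and horizons disjoint from the ergoregion, which we do not treat. Keir \cite{Keir} proved a weaker instability for evanescent ergosurfaces, and Shlapentokh-Rothman \cite{SR} constructed growing modes for massive fields on Kerr. For general horizonless ergoregions we know of no earlier power-law lower bound, and of no proof that growing modes exist, even in axisymmetry.

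Mena and Oliveira \cite{MO} recently posed the problem in Einstein-Maxwell-Scalar (EMS) theories, where a probe scalar field obeys a Klein-Gordon equation with a variable potential. They showed that the energy is non-increasing and can be negative initially. They left the instability itself, and the divergence of the radiated energy, as conjectures.

Here we prove the instability, for couplings of any sign and size, and go beyond unboundedness in three ways. First, we replace the unique continuation hypothesis by a condition on the metric at a single point. Second, we show that the energy exceeds $t^\alpha$ along a sequence of times, for each $\alpha<1/2$. Third, in axisymmetry we prove that exponentially growing modes exist and determine the order of their number.

Section \ref{EMS} recalls the model and Section \ref{setup} states the theorem. Section \ref{energy} collects energy identities and estimates for waves in the far region. Section \ref{proof} contains the proof, and Section \ref{conclusion} lists what remains open.

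Latin tensor indices are spatial, $\partial$ is the spacetime gradient, $\la t\ra=(1+t^2)^{1/2}$, and $B_\rho=\{r\le\rho\}\subset\R^3$. Convolutions are in time, and $\hat\theta(\omega)=\int e^{i\omega t}\theta\,dt$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Einstein-Maxwell-Scalar (EMS) models}\label{EMS}

For a coupling function $\mathsf f=1+\lambda\mathsf h(\phi)$ and Faraday tensor $F_{\mu\nu}$, the scalar field equation is $\Box_g\phi=\frac14\mathsf f'(\phi)F_{\mu\nu}F^{\mu\nu}$. As in \cite{MO}, we fix a stationary metric and Maxwell field and expand to first order in $\phi$. This gives
\begin{equation}\label{KG}
\Box_g\phi-\lambda H\phi=F_*,
\end{equation}
where $H=\frac14\mathsf h''(0)F_{\mu\nu}F^{\mu\nu}$ and $F_*=\frac\lambda4\mathsf h'(0)F_{\mu\nu}F^{\mu\nu}$. The difference of two solutions satisfies
\begin{equation}\label{hom}
L\psi:=(\Box_g-V)\psi=0,\qquad V=\lambda H.
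\end{equation}
A growing solution of \eqref{hom} therefore makes every solution of \eqref{KG} unstable, whatever $F_*$ is. We use only that $V$ is real, time-independent and decaying. For a Coulomb field $V=O(r^{-4})$. Since $L$ is real, we may work with complex solutions.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Geometric setup and main result}\label{setup}

\begin{assumption}\label{ass}
The smooth spacetime $(M,g)$ and the potential $V$ satisfy:
\begin{enumerate}
\item {\bf (Stationarity)} $M=\R_t\times\Sigma$, the slices $\Sigma_t$ are spacelike, and $T=\partial_t$ is Killing.
\item {\bf (Regular interior)} $\Sigma$ is a connected $3$-manifold without boundary. It is the union of a compact set and an end $\{r>R_*\}\subset\R^3$.
\item {\bf (Asymptotic flatness)} On the end, $\partial^\gamma(g_{\mu\nu}-\eta_{\mu\nu})=O(r^{-1-|\gamma|})$ for all $\gamma$, where $\eta$ is the Minkowski metric.
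\item {\bf (Ergoregion)} The function $W=g(T,T)$ is positive somewhere.
\item {\bf (Probe scalar field)} $V\in C^\infty(\Sigma)$ is real and $\partial^\gamma V=O(r^{-3-|\gamma|})$ for all $\gamma$.
\end{enumerate}
\end{assumption}

Let $\Omega\subset\Sigma$ be the component of $\{W<0\}$ that contains all large $r$. Each part of the theorem uses one of the following conditions.
\begin{itemize}
\item[(N)] {\bf (One regular point)} At some $p\in\partial\Omega$ the covector $dW$ is non-zero and spacelike.
\item[(U)] {\bf (Unique continuation)} There is a non-empty open $\mathcal U\subset\R\times\{W>0\}$ such that every distributional solution of \eqref{hom} vanishing on $\R\times\Omega$ vanishes on $\mathcal U$.
\item[(A)] {\bf (Axisymmetry)} An effective circle action on $\Sigma$, with generator $\Phi$ of period $2\pi$, preserves $g$, $V$ and $r$. At each point the span of $T$ and $\Phi$ contains a timelike vector.
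\end{itemize}

\begin{Remark}
Condition (U) is the hypothesis of \cite{Moschidis,MO}, stated here for distributions and for the exterior component $\Omega$. Condition (N) is very mild. On $\partial\Omega$ the covector $dW$ annihilates the null vector $T$, so it is spacelike or proportional to $g(T,\cdot)$. Thus, if $dW\neq0$ on $\partial\Omega$, then (N) holds unless $\R\times\partial\Omega$ is a Killing horizon. The span condition in (A) holds whenever the shift vector is proportional to $\Phi$, as in the standard metrics of rotating stars.
\end{Remark}

We measure the size of a wave by the positive energy
$$\En[\psi](t)=\int_{\Sigma_t}\big(|n_\Sigma\psi|^2+|\nabla_\Sigma\psi|^2\big)\,dS,$$
where $n_\Sigma$ is the unit normal. Let $\mathcal H$ be the completion, in this energy, of the smooth compactly supported data. Up to a factor $2$, the conserved $T$-energy of \eqref{hom} is $E(\psi)=E(\psi,\psi)$, where
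\begin{equation}\label{E}
E(\phi,\psi)=\int_{\Sigma_t}\big(-g^{00}\partial_t\phi\,\partial_t\bar\psi+g^{ij}\partial_i\phi\,\partial_j\bar\psi+V\phi\bar\psi\big)\sqrt{|g|}\,dx .
\end{equation}
We write $E_{r\ge\rho}$ for the same integral over $\{r\ge\rho\}$.

\begin{thm}\label{main}
Suppose that Assumption \ref{ass} holds and that $R$ is sufficiently large.
\begin{enumerate}
\item Assume (N) or (U). For all $\rho\ge R$ and $j\ge0$ there is $k\in C_c^\infty(\R\times\{r>\rho\})$ such that the retarded solution of $L\psi=\partial_t^jk$ has $E(\psi)<0$ once the source is switched off.

\item Assume (N) or (U), and let $D\subset\Sigma$ be any compact set containing $\{2R\le r\le3R\}$. For a residual set of real data in the Fr\'echet space of smooth data supported in $D$, the solution of \eqref{hom} satisfies
\begin{equation}\label{power}
\limsup_{t\to\infty}\,t^{-\alpha}\,\En[\psi](t)=\infty\qquad\text{for every }\alpha<\tfrac12 .
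\end{equation}

\item Assume (A). Let $N_m$ be the number of modes
$$\psi=e^{-i\omega t}u,\qquad \im\omega>0,\qquad \Phi u=imu,\qquad u\in H^1(\Sigma)\cap C^\infty(\Sigma),$$
counted with their algebraic multiplicity as eigenvalues of $i\partial_t$ on $\mathcal H$. There are $c,C,m_0>0$ such that
\begin{equation}\label{count}
cm^2\le N_m\le Cm^2\qquad\text{for all integers }|m|\ge m_0 .
\end{equation}
For each such $m$ there is $\gamma_m>0$ with the following property. For all smooth compactly supported data of azimuthal number $m$ outside a proper subspace, and all $\rho\ge R$,
\begin{equation}\label{flux}
E_{r\ge\rho}(\re\psi)(t)-E_{r\ge\rho}(\re\psi)(0)\ge e^{\gamma_mt}\qquad\text{for all large }t .
\end{equation}
\end{enumerate}
\end{thm}

The left side of \eqref{flux} is the energy radiated through $\{r=\rho\}$ up to time $t$. Since $E$ is conserved and is coercive on $\{r\ge R\}$ (see \eqref{coercive}), statement \eqref{power} also holds for the local energy $\int_{\Sigma_t\setminus\{r>R\}}(|\partial\psi|^2+|\psi|^2)$. The three parts are proved in Sections \ref{part1}, \ref{part2} and \ref{part3}.

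%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Energy integrals}\label{energy}

\subsection{Basic identities}

Let $U(t)$ be the evolution group of \eqref{hom} on $\mathcal H$. Hardy's inequality and the standard energy estimate give
\begin{equation}\label{basic}
|E(\phi,\psi)|\lesssim\En[\phi]^{1/2}\En[\psi]^{1/2},\qquad\|U(t)\|\le e^{C_0|t|}.
\end{equation}
Integration by parts gives
\begin{equation}\label{dE}
\frac d{dt}E(\phi,\psi)=-\int_{\Sigma_t}\big(L\phi\,\partial_t\bar\psi+\partial_t\phi\,\overline{L\psi}\big)\sqrt{|g|}\,dx .
\end{equation}
Let $G_+$ and $G_-$ be the retarded and advanced inverses of $L$, let $G=G_+-G_-$, and let $\la\cdot,\cdot\ra$ be the spacetime $L^2$ product. The energy left behind by a source $f\in C_c^\infty(M)$ is
\begin{equation}\label{Q}
\mathcal Q(f):=E(Gf)=-2\re\la\partial_tG_+f,f\ra .
\end{equation}
By \eqref{basic}, this Hermitian form is bounded by $C(\int e^{C_0|t|}\|f(t)\|_{L^2}dt)^2$. Hence it is continuous on $C_c^\infty(M)$.

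The matrix $(g^{ij})$ is positive definite exactly where $W<0$. There, elliptic regularity converts bounds on all time derivatives of a solution into bounds on all derivatives. We also use the following consequence of unique continuation for time-independent coefficients \cite{Tataru,RZ}.
\begin{itemize}
\item[(T)] Let $O\subset\{W<0\}$ be open and connected. A solution on $\R\times O$ that vanishes on $\R\times O'$, for some non-empty open $O'\subset O$, vanishes on $\R\times O$.
\end{itemize}
This covers distributions, because mollification in time makes them smooth on $\R\times O$.

We shall need a version of Friedman's negative energy data \cite{Friedman}. Near a point where $W>0$, choose a real function $\varphi(x)$ with $d\varphi$ timelike. The covector $d\varphi-\omega\,dt$ is null for two distinct real values $\omega_1(x),\omega_2(x)$. Their product is $g^{-1}(d\varphi,d\varphi)/g^{00}>0$, and we order them so that $|\omega_1|<|\omega_2|$. Take data
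\begin{equation}\label{data}
\psi=e^{im\varphi}a,\qquad\partial_t\psi=-im\omega_1\psi,
\end{equation}
with $a$ smooth and supported in a fixed small neighbourhood. By \eqref{hom} and induction,
$$\partial_t^j\psi|_{t=0}=e^{im\varphi}\Big[(-im\omega_1)^ja+\sum_{l=1}^jm^{j-l}P_{jl}a\Big],$$
where $P_{jl}$ are differential operators of order at most $l$. Suppose that $\|a\|_{H^l}\le(\delta|m|)^l\|a\|_{L^2}$ for $1\le l\le j+1$. For small $\delta$ we obtain
\begin{equation}\label{WKB}
\begin{aligned}
E(\partial_t^j\psi)&=m^{2j+2}\Big(\int|g^{00}|\,\omega_1^{2j}\,\omega_1(\omega_1-\omega_2)|a|^2\sqrt{|g|}\,dx+O(\delta)\|a\|_{L^2}^2\Big)\\
&\le-cm^{2j+2}\|a\|_{L^2}^2 .
\end{aligned}
\end{equation}

\subsection{Waves in the far region}

For $R$ large, the exterior Hardy inequality $\int_{r\ge\rho}r^{-2}|u|^2dx\le4\int_{r\ge\rho}|\partial_ru|^2dx$ gives
\begin{equation}\label{coercive}
E_{r\ge\rho}(\psi)\simeq\int_{r\ge\rho}|\partial\psi|^2dx\qquad(\rho\ge R).
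\end{equation}
Cutting off $g-\eta$ and $V$ at scale $R$, we obtain an operator $L_0=\Box_{g_0}-V_0$ on $\R^{1+3}$. It equals $L$ for $r\ge R$ and $\Box_\eta$ for $r\le R/2$. Denote its propagators by $G^0_\pm$ and $G^0$, and its conserved energy by $E_0\simeq\|\partial\psi\|_{L^2}^2$.

For $R$ large, $L_0$ is a small asymptotically flat perturbation of $\Box_\eta$. The local energy decay theorem of Metcalfe and Tataru \cite{MT} (see also \cite[Section 1]{MST}) then implies, uniformly on $\{t\le\tau\}$ and for $v$ vanishing in the far past,
\begin{equation}\label{LED}
\mathcal N(v):=\|\partial v\|_{L^\infty L^2}+\|\la r\ra^{-1}\partial v\|_{L^2L^2}+\|\la r\ra^{-2}v\|_{L^2L^2}\lesssim\|L_0v\|_{L^1L^2}.
\end{equation}

The next lemma is proved by commuting with a scaling field, a standard technique (see e.g.\ \cite{Tataru2}). Let $\Pi_\pm$ be the Fourier multipliers $\mathbf 1_{\pm\xi>0}$ in the variable $r$, for the transform $\int e^{i\xi r}(\cdot)\,dr$.

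\begin{lem}\label{decay}
Let $k$ be supported in $[-1,1]\times B_{\rho_0}$, with $\partial_t^ik\in L^2$ for all $i$, and let $u_\pm=G^0_\pm k$. The following hold with constants controlled linearly by finitely many of the norms $\|\partial_t^ik\|_{L^2}$.
\begin{enumerate}
\item[(i)] $\|\partial_t^ju_\pm(t)\|_{H^1(B_{\rho_0})}\lesssim\la t\ra^{-j/2}$ for all $j$.
\item[(ii)] If $\hat\theta,\beta\in C_c^\infty(0,\infty)$, then for all $N$ and all large $\rho$,
$$\big\|\Pi_\pm\big[\beta(r/\rho)\,\theta*u_\pm(t)\big]\big\|_{L^2(\R_r\times\mathbb S^2)}\lesssim\rho^{-N}\la t\ra^{-N}.$$
\end{enumerate}
\end{lem}

\begin{proof}
Consider $u=u_+$. Let $S=t\partial_t+b(r)\partial_r$, where $b=0$ for $r\le\rho_0+1$ and $b=r$ for large $r$. Let $\mathcal C$ be the class of operators $\sum_{|\gamma|\le2}c_\gamma(x)\partial^\gamma$ with $c_\gamma$ a symbol of order $|\gamma|-3$. Commutation with $S$ preserves $\mathcal C$, and $L_0S-(S+2)L_0\in\mathcal C$. Hence
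\begin{equation}\label{comm}
L_0S^ju=(S+2)^jk+\sum_{i<j}C_{ij}S^iu,\qquad C_{ij}\in\mathcal C .
\end{equation}
Spatial ellipticity gives $\|C_{ij}v\|_{L^2L^2}\lesssim\mathcal N(v)+\mathcal N(\partial_tv)+\|L_0v\|_{L^2L^2}$. We claim that, on $\{t\le\tau\}$ with $\tau\ge1$,
\begin{equation}\label{Sj}
\mathcal N(S^ju)+\|L_0S^ju\|_{L^2L^2}\lesssim\tau^{j/2}.
\end{equation}
For $j=0$ this is \eqref{LED}. Assume it for all $i<j$, and apply it to both $k$ and $\partial_tk$. Since $\partial_tS^i=(S+1)^i\partial_t$, equation \eqref{comm} gives $\|L_0S^ju\|_{L^2L^2}\lesssim\tau^{(j-1)/2}$. Cauchy-Schwarz in time and \eqref{LED} complete the induction.

On $B_{\rho_0}$ we have $t^j\partial_t^j=S(S-1)\cdots(S-j+1)$. So (i) follows from \eqref{Sj} and Hardy's inequality.

On the support of $\beta(r/\rho)u$, for large $\rho$, we have $S=t\partial_t+r\partial_r$, and $t\ge c\rho$ by finite speed of propagation. For $\omega\in\operatorname{supp}\hat\theta$ and $\xi\ge0$, the phase $\Theta=\omega t+\xi r$ satisfies $S\Theta=\Theta\gtrsim t+\rho\la\xi\ra$. The $l$-th $\omega$-derivative of the Fourier transform of $\beta(r/\rho)u$ is the oscillatory integral $\iint(it)^le^{i\Theta}\beta(r/\rho)u\,dr\,dt$. Integrate by parts $j$ times with $S$. By \eqref{Sj}, its $L^2(\mathbb S^2)$ norm is at most
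$$C\int_{c\rho}^\infty(t+\rho\la\xi\ra)^{-j}\,t^{\,l+(j+1)/2}\,dt,$$
which is $O((\rho\la\xi\ra)^{-N})$ for $j$ large. Fourier inversion gives (ii). For $u_-$ the argument is the same, with $t\le-c\rho$ and $\xi\le0$.
\end{proof}

By (i) and ellipticity, if $k\in C_c^\infty(\R^4)$, then $\partial_t^6G^0_\pm k$ and all its derivatives are $O(\la t\ra^{-3})$ on compact spatial sets. In particular this holds for the free waves in
$$\mathcal F=\{\partial_t^6G^0k:\ k\in C_c^\infty(\R^4)\}.$$

The next lemma is a Rellich-type theorem: a source that does not radiate produces no exterior field, even if it grows in time. Its second step adapts Kato's monotonicity argument \cite{Kato}.

\begin{lem}\label{rellich}
Let $h$ be supported in $\R\times B_{\rho_0}$, with $\la t\ra^{-2}h\in L^2$. Let $\hat\theta\in C_c^\infty$ be supported in $(0,\infty)$ or in $(-\infty,0)$. If $\la h,\theta*G^0k\ra=0$ for all $k\in C_c^\infty(\R^4)$, then $\la h,\theta*G^0_+k\ra=0$ for all $k\in C_c^\infty(\R\times\{r>\rho_0\})$.
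\end{lem}

\begin{proof}
\emph{Step 1: rapid decay in $r$.} By conjugation we may assume $\operatorname{supp}\hat\theta\subset(0,\infty)$. Replace $h$ by $\theta_1*h$, where $\hat\theta_1\in C_c^\infty$ equals $1$ on $\operatorname{supp}\hat\theta$. This does not change the pairings. We can now write $h=\sum_{n\in\mathbb Z}h_n$, with $h_n$ supported in $|t-n|\le1$ and $\|\partial_t^ih_n\|_{L^2}\lesssim_i\la n\ra^2$. Put
$$w_\pm=\sum_n\tilde\theta*G^0_\pm h_n,\qquad\tilde\theta(t)=\overline{\theta(-t)}.$$
Since $\tilde\theta$ is a derivative of any order of a Schwartz function, Lemma \ref{decay}(i) shows that the sums converge locally. By duality, $\la w_\pm,k\ra=\la h,\theta*G^0_\mp k\ra$. So the hypothesis says that $w_+=w_-=:w$, and we must show that $w=0$ for $r>\rho_0$. There $L_0w=0$, so by (T) it suffices to treat large $r$.

Apply Lemma \ref{decay}(ii) with $\Pi_+$ to $w_+$ and with $\Pi_-$ to $w_-$, and add the results. This gives
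$$\|w(t)\|_{L^2(\rho\le r\le2\rho)}\lesssim\rho^{-N}\la t\ra^2\qquad\text{for all }N.$$
The same holds for time derivatives, on differentiating $\tilde\theta$, and hence for all derivatives.

\emph{Step 2: vanishing.} Let $\varpi$ be the convolution of $\la s\ra^{-4}$ with a non-zero, non-negative Schwartz function whose Fourier transform has compact support. Then $\varpi\simeq\la s\ra^{-4}$ and $|\varpi^{(j)}|\lesssim\la s\ra^{-j}\varpi$. Set $v=\varpi(t/r)w$. For large $r$,
$$|L_0v|\lesssim r^{-1}(|\partial v|+|v|).$$
In the rest of this proof, norms and products are those of $L^2(\R_t\times\mathbb S^2)$, and a prime is $\partial_r$. All derivatives of $v$ decay rapidly in $r$ in this norm. For large $r$ the time frequencies of $v$ lie in a fixed compact subset of $(0,\infty)$. Thus $\|\partial_tv\|\simeq\|v\|$, and likewise for derivatives of $v$.

Transport the angular coordinates along $g^{rj}\partial_j/g^{rr}$, which removes the mixed radial-angular terms of $(g^{ij})$. The angular part of this field is $O(r^{-2})$ in $C^\infty(\mathbb S^2)$, so the change of coordinates is bounded in $C^\infty$. Dividing the equation by $g^{rr}$, we obtain
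\begin{equation}\label{ode}
\|v''-\partial_t^2v-r^{-2}Av\|\lesssim r^{-1}\big(\|v'\|+\|v\|+r^{-1}\|A^{1/2}v\|\big).
\end{equation}
Here $A(r)=-\operatorname{div}_{\mathbb S^2}(\gamma_r^{-1}d\,\cdot)\ge0$, for uniformly equivalent metrics $\gamma_r$ on $\mathbb S^2$ with $\gamma_r'=O(r^{-2})$. Hence $|\la A'z,z\ra|\le c_0r^{-2}\la Az,z\ra$ for some $c_0>0$.

For $\ell$ large, put $z=(r+2c_0)^\ell v$ and $\mu=\ell/(r+2c_0)$, and define
\begin{align*}
e&=z''-2\mu z'+\mu^2z-\partial_t^2z-r^{-2}Az,\\
\mathcal K&=\|z'\|^2+\mu^2\|z\|^2+\|\partial_tz\|^2-r^{-2}\la Az,z\ra .
\end{align*}
Differentiation gives
\begin{align*}
\mathcal K'+\frac{2\mathcal K}{r+c_0}\ge{}&4\mu\|z'\|^2+\frac{2\|\partial_tz\|^2}{r+c_0}+\frac{2c_0\mu^2\|z\|^2}{(r+c_0)(r+2c_0)}-2\|z'\|\|e\|\\
&+r^{-2}\Big[\frac{2c_0}{r(r+c_0)}\la Az,z\ra-\la A'z,z\ra\Big].
\end{align*}
The bracket is non-negative for $r\ge c_0$. The first three terms on the right are at least
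$$c\,\ell r^{-1}\|z'\|^2+c\,(r^{-1}+\ell^2r^{-4})\|z\|^2.$$
Wherever $\mathcal K\ge0$, inequality \eqref{ode} gives $\|e\|\lesssim r^{-1}(\|z'\|+(1+\mu)\|z\|)$. For large $\ell$ this implies
$$2\|z'\|\|e\|\le c\,\ell r^{-1}\|z'\|^2+C(\ell^{-1}r^{-1}+\ell r^{-3})\|z\|^2 .$$
Since $r^{-1}+\ell^2r^{-4}\ge\ell^{4/3}r^{-3}$, the error is absorbed for all large $\ell$, uniformly in $r$ beyond a fixed radius. So $(r+c_0)^2\mathcal K$ is non-decreasing wherever it is non-negative.

If $v(r_0)\ne0$ at some large $r_0$, then $\mathcal K(r_0)>0$ for $\ell$ large. It follows that $\mathcal K\gtrsim r^{-2}$ for $r\ge r_0$, which contradicts rapid decay.
\end{proof}

By the duality between unique continuation and Runge approximation \cite{Lax}, the field of a distant source can now be imitated by free waves, uniformly in time.

\begin{lem}\label{runge}
Let $k\in C_c^\infty(\R\times\{r>5R\})$, $\sigma\in C_c^\infty(\R)$ and $f=\sigma*\partial_t^9k$. There are $\phi^{(n)}\in\mathcal F$ such that, for every $\gamma$,
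$$\sup_{\R\times B_{4R}}\la t\ra^2\,|\partial^\gamma(\phi^{(n)}-G^0_+f)|\to0 .$$
\end{lem}

\begin{proof}
Let $Y$ be the space with norm $\|\la t\ra^2z\|_{L^2(\R\times B_{5R})}$, and let $h\in Y^*$ annihilate $\mathcal F$. Every $\theta$ as in Lemma \ref{rellich} is a sixth derivative of a Schwartz function, and $\mathcal F$ is invariant under time translation. So the hypothesis of that lemma holds, and $\la h,\theta*G^0_+k\ra=0$.

The smooth function $c(s)=\la h,\partial_t^6G^0_+k(\cdot-s)\ra$ therefore has Fourier support in $\{0\}$. It is $O(\la s\ra^2)$, so it is a polynomial of degree at most $2$. Hence $\la h,\partial_t^9G^0_+k\ra=-c'''(0)=0$.

By Hahn-Banach, $\partial_t^9G^0_+k$ is a limit in $Y$ of elements of $\mathcal F$. Convolution with $\sigma$ preserves $\mathcal F$ and gives convergence of all time derivatives. The differences solve $L_0z=0$ on $\R\times B_{5R}$, so interior elliptic estimates finish the proof.
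\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorem 1}\label{proof}

\subsection{Proof of part 1}\label{part1}

We first find a source close to the ergoregion, and then move it outwards.

\medskip\noindent\emph{Step 1: a source in $\Omega$, assuming (N).} The idea is to magnify a neighbourhood of $p$ until the equation becomes a Schr\"odinger equation with a linear potential.

At $p$ the covector $T^\flat=g(T,\cdot)$ annihilates $T$, so it belongs to $T_p^*\Sigma$. On that space $g^{-1}$ is non-negative, with kernel spanned by $T^\flat$. We can therefore choose coordinates on $\Sigma$, centred at $p$, with $x^2=W$ and with
$$dx^1=T^\flat,\qquad g^{01}=1,\qquad g^{1i}=g^{23}=0,\qquad g^{22}=g^{33}=:\gamma>0\qquad\text{at }p.$$
Near $p$ write $dx^1=T^\flat+\xi$, with $\xi=O(|x|)$. From $dx^1(T)=0$ we get $\xi(T)=-W$, and so
$$g^{11}=W+2\xi(T)+O(|x|^2)=-W+O(|x|^2).$$
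Near $p$, the set $\{x^2<0\}$ lies in $\Omega$.

Put $s=t/\epsilon$, $y=x/\epsilon^2$ and $\psi_\epsilon=e^{ix^1/\epsilon^3}a(s,y)$, with $a$ Schwartz in $y$. We suppress a fixed cutoff to the chart, which contributes $O(\epsilon^\infty)$. Substitution gives
\begin{equation}\label{blowup}
L\psi_\epsilon=\epsilon^{-4}e^{ix^1/\epsilon^3}\big[(2i\partial_s-P)a+\epsilon\,c_\epsilon(s,y)\big],\qquad P=-\gamma(\partial_{y_2}^2+\partial_{y_3}^2)-y_2 .
\end{equation}
For bounded $s$, the functions $c_\epsilon$ and $\partial_sc_\epsilon$ are bounded in the Schwartz class.

The operator $P$ is a Stark Hamiltonian, and its unitary group preserves the Schwartz class by the Avron-Herbst formula \cite{AH}. Take a non-zero $b=b_1(y_1)b_2(y_2)b_3(y_3)\in C_c^\infty(\{y_2<0\})$. The spectral measure of $b_2$ for $-\gamma\partial_{y_2}^2-y_2$ has density proportional to
$$\Big|\int b_2(y_2)\operatorname{Ai}\big(-\gamma^{-1/3}(y_2+\nu)\big)\,dy_2\Big|^2 .$$
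The integral is a non-zero entire function of $\nu$, so this measure has support $\R$. The spectral measure $\mathsf m_b$ of $b$ for $P$ is its convolution with a non-zero positive measure. Hence $\mathsf m_b$ also has support $\R$.

For $\theta=\theta_0^{(j)}$ with $\theta_0\in C_c^\infty(\R)$, let $a$ be the retarded solution of $(2i\partial_s-P)a=\theta(s)b(y)$. After the source is switched off,
$$(Pa,a)_{L^2_y}=\frac14\int\nu\,|\hat\theta(\nu/2)|^2\,d\mathsf m_b(\nu)=:e_0 .$$
This integral is negative when $0\ne\hat\theta_0\in C_c^\infty(-\infty,0)$, and it is continuous in $\theta_0$ for the Schwartz topology. So we can fix $\theta_0\in C_c^\infty(\R)$ with $e_0<0$.

Let $f_\epsilon=\epsilon^{-4}e^{ix^1/\epsilon^3}\theta(s)b(y)$. It is the $j$-th time derivative of an element of $C_c^\infty(\R\times\Omega)$. Since $dt\,dx=\epsilon^7ds\,dy$,
$$-2\re\la\partial_t\psi_\epsilon,f_\epsilon\ra=\epsilon^2\sqrt{|g|}(p)\,e_0+O(\epsilon^3),\qquad\|f_\epsilon\|_{L^1L^2}=O(1).$$

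It remains to estimate the error $r_\epsilon=L\psi_\epsilon-f_\epsilon$ on the relevant time interval, whose length is $O(\epsilon)$. By \eqref{blowup}, $\|\partial_tr_\epsilon(t)\|_{L^2}\lesssim\epsilon^{-1}$. The phase has frequency $\epsilon^{-3}$, while the amplitude varies on the scale $\epsilon^2$. Repeated integration by parts in $x^1$ therefore gives $\|\partial_tr_\epsilon(t)\|_{H^{-1}}\lesssim\epsilon^2$. The dual of the energy estimate now yields
$$\|\partial_t(G_+f_\epsilon-\psi_\epsilon)\|_{L^\infty L^2}\lesssim\|\partial_tr_\epsilon\|_{L^1H^{-1}}\lesssim\epsilon^3 .$$
By \eqref{Q}, $\mathcal Q(f_\epsilon)=\epsilon^2\sqrt{|g|}(p)\,e_0+O(\epsilon^3)$, which is negative for small $\epsilon$.

\medskip\noindent\emph{Step 2: a source in $\mathcal U$, assuming (U).} Take the data \eqref{data} on a slice meeting $\mathcal U$, with $a\ne0$ fixed and supported in $\mathcal U$, and with $m$ large. Let $k=L(\zeta\psi)$, where $\zeta(t)$ passes from $0$ to $1$ in a short interval around that slice. Then $k\in C_c^\infty(\mathcal U)$ and $Gk=\psi$. By \eqref{WKB}, $\mathcal Q(\partial_t^jk)<0$.

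\medskip\noindent\emph{Step 3: moving the source.} Let
$$X=L\,C_c^\infty(M)+C_c^\infty(\R\times\{r>\rho\}).$$
A distribution annihilating $X$ solves \eqref{hom} and vanishes for $r>\rho$. By (T) it vanishes on $\R\times\Omega$, and under (U) it also vanishes on $\mathcal U$. By Hahn-Banach, the function $k$ found in Step 1 or Step 2 lies in the closure of $X$ in $C_c^\infty(M)$.

The form $k\mapsto\mathcal Q(\partial_t^jk)$ is continuous, so it is negative somewhere on $X$. Since $GL=0$ on $C_c^\infty(M)$, it is negative somewhere on $C_c^\infty(\R\times\{r>\rho\})$. \qed

\subsection{Proof of part 2}\label{part2}

Suppose that growth is slow. We use part 1 to construct an incoming wave that is amplified by scattering. We then show that $n$ time translates of this wave leave behind more negative energy than the interior can hold.

Fix $0<\alpha<1/2$. It suffices to show that the real data with $\sup_{t\ge0}\la t\ra^{-\alpha}\En[\psi](t)<\infty$ form a meagre set, since we can then take a sequence $\alpha\uparrow1/2$. Suppose they do not. The Banach-Steinhaus theorem gives $l$ such that
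\begin{equation}\label{hyp}
\|U(t)d\|_{\mathcal H}\lesssim\la t\ra^{\alpha/2}\|d\|_{C^l}\qquad(t\ge0)
\end{equation}
for all smooth data $d$ supported in $D$, real or complex.

Let $\chi$ equal $1$ on $\Sigma\setminus\{r>2R\}$, vanish for $r\ge3R$, and be a smooth non-increasing function of $r$ in between. Put $\chi_e=1-\chi$. Split $E=E_{\rm in}+E_{\rm out}$ by inserting $\chi$ and $\chi_e$ into the integrand of \eqref{E}. By \eqref{coercive}, $E_{\rm out}\ge0$. For free waves we also have $E_{\rm out}\lesssim E_0$.

\medskip\noindent\emph{Step 1: an amplified wave.} For smooth functions on $\R\times\{2R\le r\le3R\}$, write $|z|_*=\sup\la t\ra^2\sum_{|\gamma|\le l+1}|\partial^\gamma z|$. When $|z|_*<\infty$, Duhamel's formula and \eqref{hyp} define $\mathcal Rz=G_+[L,\chi]z$, with
\begin{equation}\label{Rz}
\En[\mathcal Rz](t)^{1/2}\lesssim|z|_*\int_{-\infty}^t\la t-s\ra^{\alpha/2}\la s\ra^{-2}ds .
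\end{equation}
The integral is $O(\la t\ra^{\alpha/2})$, and it tends to $0$ as $t\to-\infty$. Consequently the form
$$\Lambda(z,z')=\la\partial_t\mathcal Rz,[L,\chi]z'\ra-\la[L,\chi]z,\chi_e\partial_tz'\ra$$
satisfies $|\Lambda(z,z')|\lesssim|z|_*|z'|_*$. If $z'$ is defined on $\R^4$, then $L(\chi_ez')=\chi_eL_0z'-[L,\chi]z'$. For the functions $z'$ used below, \eqref{dE} then gives
\begin{equation}\label{Lambda}
\big[E(\mathcal Rz,\chi_ez')\big]_{t=-\infty}^{t=+\infty}=\Lambda(z,z')-\la\partial_t\mathcal Rz,\chi_eL_0z'\ra .
\end{equation}

By part 1 and the continuity of $\mathcal Q$, there is $f=\sigma*\partial_t^9k$ as in Lemma \ref{runge} with $\mathcal Q(f)<0$. Put $u_\pm=G^0_\pm f$. Uniqueness of retarded solutions gives $G_+f=\chi_eu_++\mathcal Ru_+$. For $(z,z')=(u_+,u_-)$ the left side of \eqref{Lambda} vanishes, by the supports of $u_\pm$. So $\Lambda(u_+,u_-)=\la\partial_t\mathcal Ru_+,f\ra$. Using \eqref{Q} for both $L$ and $L_0$, we find
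$$\mathcal Q(f)=E_0(G^0f)-2\re\Lambda(u_+,u_-)<0.$$

By Lemma \ref{runge}, choose $\phi_0\in\mathcal F$ with $|\phi_0-u_+|_*$ small, and set $\psi_0=\phi_0-G^0f\in\mathcal F$. Then $\psi_0-u_-=\phi_0-u_+$, and the continuity of $\Lambda$ gives
\begin{equation}\label{neg}
q_\infty:=E_0(\phi_0-\psi_0)-2\re\Lambda(\phi_0,\psi_0)<0 .
\end{equation}

The function $\phi=\chi_e\phi_0+\mathcal R\phi_0$ solves \eqref{hom}. By \eqref{Rz},
\begin{equation}\label{growth}
\En[\partial_t^i\phi](t)\lesssim\la t\ra^\alpha\qquad(i=0,1,2).
\end{equation}
Letting $t\to-\infty$ shows that $E(\phi)=E_0(\phi_0)$. Define
$$q(t)=E_{\rm in}(\phi)+E_{\rm out}(\phi-\psi_0)=E(\phi)-2\re E_{\rm out}(\phi,\psi_0)+E_{\rm out}(\psi_0),$$
evaluated on $\Sigma_t$. Recall that $\phi_0$ and $\psi_0$ are locally $O(t^{-3})$. As $t\to+\infty$, we therefore have $E_{\rm out}(\psi_0)\to E_0(\psi_0)$. By \eqref{growth} and \eqref{Lambda} we also have
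$$E_{\rm out}(\phi,\psi_0)=E(\phi,\chi_e\psi_0)+o(1)\to E_0(\phi_0,\psi_0)+\Lambda(\phi_0,\psi_0).$$
Hence $q(t)\to q_\infty<0$.

\medskip\noindent\emph{Step 2: the capacity of the interior.} Let $\mathcal X$ be the Hilbert space of solutions of \eqref{hom} with norm $\|v\|_{\mathcal X}^2=\sum_{i\le2}\En[\partial_t^iv](0)$.

\begin{lem}\label{width}
For each $\epsilon>0$ and $j\ge1$ there is a subspace of $\mathcal X$ of codimension less than $j$ on which, at $t=0$,
$$|E_{\rm in}(v)|\le C_\epsilon\,j^{-1/2+\epsilon}\|v\|_{\mathcal X}^2 .$$
\end{lem}

\begin{proof}
Cover $\operatorname{supp}\chi$ by finitely many coordinate cubes. Let $Jv$ be the collection of restrictions of $(v,\partial_tv)|_{t=0}$ to these cubes. Testing \eqref{hom} against $\chi\bar v$ on $\Sigma_0$ expresses $\int\chi g^{ij}\partial_iv\,\partial_j\bar v$ through terms that each contain an undifferentiated $\bar v$. Thus
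\begin{equation}\label{Ein}
|E_{\rm in}(v)|\lesssim\|v\|_{\mathcal X}\|Jv\|_{L^2}.
\end{equation}

The local Strichartz estimates for smooth metrics \cite{MSS,Tataru3} state that $\|v\|_{L^q_tL^p_x}\lesssim\En[v](0)^{1/2}$ on compact spacetime sets, for $6\le p<\infty$ and $1/q+3/p=1/2$. Apply them to $v$, $\partial_tv$ and $\partial_t^2v$, and use the Sobolev inequality in time. This gives $\|Jv\|_{L^p}\lesssim_p\|v\|_{\mathcal X}$ for all $p<\infty$. Clearly also $\|Jv\|_{H^1}\lesssim\|v\|_{\mathcal X}$.

Divide each cube into $j^3$ equal cubes, and let $M_j$ be the operator that averages over each of them. The Poincar\'e and H\"older inequalities give
$$\|(1-M_j)Jv\|_{L^2}\lesssim j^{-1}\|v\|_{\mathcal X},\qquad\|M_jJv\|_{L^\infty}\lesssim j^{3/p}\|v\|_{\mathcal X}.$$
By the second bound, $\sum_i|M_jJe_i(x)|^2\lesssim j^{6/p}$ for any orthonormal basis $(e_i)$ of $\mathcal X$. So $M_jJ:\mathcal X\to L^2$ has Hilbert-Schmidt norm $O(j^{3/p})$, and its $j$-th singular value is $O(j^{3/p-1/2})$. Take $3/p\le\epsilon$ and use \eqref{Ein}.
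\end{proof}

\noindent\emph{Step 3: counting.} This step is in the spirit of Guarneri's lower bound for quantum spreading \cite{Guarneri}. For $a\in\mathbb C^n$ and any function $v$, put $v^a=\sum_{i=1}^na_i\,v(\cdot+n+i)$. Consider the Hermitian form on $\mathbb C^n$ given by
$$B(a)=E_{\rm in}(\phi^a)+E_{\rm out}(\phi^a-\psi_0^a)\qquad\text{at }t=0 .$$
Step 1 gives
\begin{equation}\label{trace}
\tr B=\sum_{i=1}^nq(n+i)=(q_\infty+o(1))\,n .
\end{equation}

We now bound the eigenvalues of $B$ from below. A wave $v\in\mathcal F$ has compactly supported data and decays locally, so $E_0(v(\cdot+s),v)=O(\la s\ra^{-3})$. Schur's test gives, uniformly in $n$,
\begin{equation}\label{schur}
0\le E(\phi^a)=E_0(\phi_0^a)\lesssim|a|^2,\qquad E_{\rm out}(\psi_0^a)\lesssim|a|^2 .
\end{equation}

By \eqref{growth}, the map $a\mapsto\phi^a\in\mathcal X$ has squared Hilbert-Schmidt norm $O(n^{1+\alpha})$. So $\|\phi^a\|_{\mathcal X}^2\lesssim n^{1+\alpha}j^{-1}|a|^2$ on a subspace of codimension less than $j$. With Lemma \ref{width}, we obtain a subspace of codimension at most $2j-2$ on which
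$$|E_{\rm in}(\phi^a)|\le\nu_j|a|^2,\qquad\nu_j=Cn^{1+\alpha}j^{-3/2+\epsilon}.$$

On this subspace we have two lower bounds for $B$. First, $B(a)\ge-\nu_j|a|^2$, because $E_{\rm out}\ge0$. Second, \eqref{schur} gives $E_{\rm out}(\phi^a)\lesssim(1+\nu_j)|a|^2$, so Cauchy-Schwarz for $E_{\rm out}$ yields
$$B(a)\ge E(\phi^a)-2E_{\rm out}(\phi^a)^{1/2}E_{\rm out}(\psi_0^a)^{1/2}\ge-C(1+\nu_j)^{1/2}|a|^2 .$$
Using the first bound when $\nu_j\le1$ and the second otherwise, we get $B(a)\ge-C\nu_j^{1/2}|a|^2$.

By the min-max principle, the $(2j-1)$-th and $2j$-th lowest eigenvalues of $B$ are at least $-C\nu_j^{1/2}$. Therefore
$$\tr B\ge-C\sum_{j\le n}\nu_j^{1/2}\ge-C\,n^{3/4+(\alpha+\epsilon)/2}.$$
Choose $\epsilon<1/2-\alpha$. The right side is then $o(n)$, which contradicts \eqref{trace} and \eqref{neg}. \qed

\subsection{Proof of part 3}\label{part3}

Let $\mathcal H_m\subset\mathcal H$ be the space of data with $\Phi\psi=im\psi$. Let $\mathcal G_m\subset\mathcal H_m$ be the span of the generalised eigenvectors of $i\partial_t$ with $\im\omega>0$, so that $N_m=\dim\mathcal G_m$. We use Pontryagin spaces, a familiar tool for Klein-Gordon equations \cite{LNT}. The main difficulty is to show that the negative energy cannot all sit at frequency zero.

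\medskip\noindent\emph{Step 1: the upper bound.} By (A), $g^{ij}\xi_i\xi_j>0$ for every spatial covector $\xi\ne0$ with $\xi(\Phi)=0$. Also $\Phi\ne0$ on the compact set $\{W\ge0\}$. So there is an invariant function $0\le\zeta\in C_c^\infty(\{\Phi\neq0\})$ such that $\tilde g^{ij}=g^{ij}+\zeta\Phi^i\Phi^j$ is uniformly positive. On $\mathcal H_m$,
\begin{equation}\label{Em}
E(\psi)=\int\Big(|g^{00}||\partial_t\psi|^2+\tilde g^{ij}\partial_i\psi\,\partial_j\bar\psi+(V-m^2\zeta)|\psi|^2\Big)\sqrt{|g|}\,dx .
\end{equation}
In the same way, the equation for a mode $e^{-i\omega t}u$ becomes an elliptic equation with real principal part $\tilde g^{ij}$. Hence $u$ is smooth. By Aronszajn's theorem \cite{Aronszajn}, $u$ vanishes identically if it vanishes on an open set.

The first two terms of \eqref{Em} are equivalent to $\En$, and the last term is compact. So the null space $\mathcal S_m$ of the form $E$ on $\mathcal H_m$ has finite dimension, and it consists of time-independent solutions. The quotient $\mathcal H_m/\mathcal S_m$ is a Pontryagin space, with a finite number $\kappa_m$ of negative directions.

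We claim that $\kappa_m\le Cm^2$ for $m\ne0$. The term in $V$ is at most a third of the gradient term on a subspace whose codimension is bounded independently of $m$. Cover $\operatorname{supp}\zeta$ by finitely many flow boxes of $\Phi$, in which $\psi=e^{im\varphi}u_0(y)$ with $y$ in a square. Divide each square into squares of side about $\delta/|m|$, and require $u_0$ to have mean zero on each. These are $O(m^2)$ conditions. For small fixed $\delta$, Poincar\'e's inequality then bounds the term in $m^2\zeta$ by a third of the gradient term. This proves the claim.

Solutions in $\mathcal G_m$ decay as $t\to-\infty$. Hence $E$ vanishes on $\mathcal G_m$, and $\mathcal G_m\cap\mathcal S_m=0$. It follows that $N_m\le\kappa_m\le Cm^2$.

\medskip\noindent\emph{Step 2: there are no non-zero real eigenvalues.} Let $\psi=e^{-i\omega t}u$ be a solution in $\mathcal H_m$, with $\omega\in\R\setminus\{0\}$. Then $u\in H^1$. Put $w=\chi_e\psi$ and $h=L_0w$, which is bounded and supported in $\R\times B_{3R}$.

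Take $\theta$ as in Lemma \ref{rellich}, with $\hat\theta(\omega)=1$. For $k\in C_c^\infty(\R^4)$ let $v=\theta*G^0_\pm k$. Both $v$ and $\partial v$ are bounded in $L^2(\R^3)$, since $\theta$ is the derivative of a Schwartz function. By Lemma \ref{decay}(i) they tend to zero locally as $|t|\to\infty$. Green's formula therefore has no boundary terms, and
$$\la h,\theta*G^0_\pm k\ra=\la w,\theta*k\ra=\la w,k\ra .$$
Lemma \ref{rellich} now gives $u=0$ for $r>3R$. By Step 1, $u=0$.

\medskip\noindent\emph{Step 3: zero frequency.} The group $U(t)$ is unitary on $\mathcal H_m/\mathcal S_m$, so its generator $i\partial_t$ is self-adjoint there. Pontryagin's theorem \cite{Pontryagin,IKL} states that such an operator has a non-positive invariant subspace of dimension $\kappa_m$, contained in its domain, on which its spectrum lies in $\{\im\omega\ge0\}$.

Let $\mathcal Z\subset\mathcal H_m$ be the preimage of this subspace, and let $\perp$ denote orthogonality for $E$. Since $\mathcal Z$ is maximal non-positive, $E\ge0$ on $\mathcal Z^\perp$. By Step 2, $\mathcal Z=\mathcal Z_0\oplus\mathcal Z_1$, where $\partial_t$ is nilpotent on $\mathcal Z_0$ and $\mathcal Z_1\subset\mathcal G_m$.

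The space $\mathcal P=\mathcal Z_0^\perp$ is closed and invariant, and its codimension is at most $\kappa_m$. It contains $\mathcal Z^\perp$ with codimension at most $N_m$. Consequently,
\begin{equation}\label{index}
\text{every $E$-negative subspace of $\mathcal P$ has dimension at most $N_m$.}
\end{equation}

Give $\mathcal H_m/\mathcal P$ the quotient Hilbert norm. The induced group is polynomial in $t$, because $E(U(t)\psi,z)=E(\psi,U(-t)z)$ for $z\in\mathcal Z_0$. So it equals $e^{-it\mathsf N}$ for a nilpotent matrix $\mathsf N$. Write $\mathsf N=\mathsf X+i\mathsf Y$ with $\mathsf X,\mathsf Y$ Hermitian. The bound $\|U(t)\|\le e^{C_0|t|}$ gives $\|\mathsf Y\|\le C_0$.

We use an elementary case of Matsaev's inequality \cite{GK}. Expanding $\tr\mathsf N^4=0$ and applying H\"older's inequality for the Schatten $4$-norm gives
$$2\|\mathsf X\|_4^4\le(\|\mathsf X\|_4+\|\mathsf Y\|_4)^4 .$$
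Thus $\|\mathsf X\|_4\le6\|\mathsf Y\|_4$, and $\|\mathsf N\|\le7C_0\kappa_m^{1/4}\lesssim|m|^{1/2}$. For smooth compactly supported data in $\mathcal H_m$, this means that
\begin{equation}\label{dist}
\operatorname{dist}_{\mathcal H}(\partial_t\psi,\mathcal P)\lesssim|m|^{1/2}\|\psi\|_{\mathcal H}.
\end{equation}

\noindent\emph{Step 4: the lower bound.} Free orbits of the circle action are dense, so one of them lies in $\{W>0\}$. Around it take coordinates $(\varphi,y)\in\mathbb S^1\times\R^2$ with $\Phi=\partial_\varphi$. At a point of this orbit some timelike covector annihilates $T$, and by (A) it does not annihilate $\Phi$. After adding a linear function of $y$ to $\varphi$, we may therefore assume that $d\varphi$ is timelike for $y$ in a small disc.

Take the data \eqref{data}, with $a(y)$ in the span of $cm^2$ disjoint translates of a bump function of width $C/(\delta|m|)$ inside this disc. For $|m|$ large, \eqref{WKB} applies with $j=1$, and
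$$E(\partial_t\psi)\le-cm^4\|a\|_{L^2}^2,\qquad\|\partial_t\psi\|_{\mathcal H}\lesssim m^2\|a\|_{L^2},\qquad\|\psi\|_{\mathcal H}\lesssim|m|\,\|a\|_{L^2}.$$
Let $\tilde\psi$ be the $\mathcal H$-orthogonal projection of $\partial_t\psi$ onto $\mathcal P$. By \eqref{dist} and \eqref{basic},
$$E(\tilde\psi)\le\big(-cm^4+C|m|^{7/2}\big)\|a\|_{L^2}^2 .$$
For large $|m|$, the $\tilde\psi$ thus form an $E$-negative subspace of $\mathcal P$ of dimension at least $cm^2$. With \eqref{index} and Step 1, this proves \eqref{count}.

\medskip\noindent\emph{Step 5: the radiated energy.} Off the unit circle, the spectrum of a unitary operator on a Pontryagin space consists of finitely many eigenvalues with Riesz projections of finite rank \cite{IKL}. The same holds for $U(1)$ on $\mathcal H_m$, since $U(1)$ is the identity on $\mathcal S_m$. The Riesz projection $\pi_m$ for $\{|z|>1\}$ has range $\mathcal G_m\ne0$. By the spectral radius formula,
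$$U(t)d=U(t)\pi_md+O(e^{\epsilon t})\qquad\text{for every }\epsilon>0 .$$
Smooth compactly supported data are dense in $\mathcal H_m$, so those with $\pi_md=0$ form a proper subspace of them.

The form $E_{r\ge\rho}$ is positive definite on $\mathcal G_m$. Indeed, by \eqref{coercive} its null vectors vanish for $r>\rho$. They form a subspace invariant under $\partial_t$. If this subspace were non-zero, it would contain a mode vanishing on an open set, contrary to Step 1.

Let $\gamma_m$ be the least value of $\im\omega$ on $\mathcal G_m$. If $\pi_md\neq0$, it follows that $E_{r\ge\rho}(\psi)(t)\gtrsim e^{3\gamma_mt/2}$ for large $t$. Finally, $E_{r\ge\rho}(\re\psi)=\frac12E_{r\ge\rho}(\psi)$, because $\psi$ and $\bar\psi$ have different azimuthal numbers. This gives \eqref{flux}. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Conclusion and future perspectives}\label{conclusion}

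Theorem \ref{main} establishes the linear instability proposed in \cite{MO}. No choice of the coupling in \eqref{KG} removes it. In general the energy exceeds every power below $t^{1/2}$ along a sequence of times. This already happens for data supported in a distant shell, whose $T$-energy is positive. In axisymmetry the growth is exponential, and so is the energy radiated through every large cylinder. We have measured radiation on such cylinders and have not constructed the radiation field at $\mathscr I^+$.

Several questions remain. The exponent $1/2$ comes from Lemma \ref{width}, and we do not claim that it is optimal. Without axisymmetry the mode equation is not elliptic in the ergoregion, and we do not know whether exponential growth always occurs. In axisymmetry, the proof gives no quantitative lower bound on $\im\omega$, which the WKB analysis of \cite{Comins} suggests is exponentially small in $|m|$. Finally, the metric and the Maxwell field were held fixed, so the non-linear EMS system is still open.

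\end{document}
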